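\documentclass[authoryear]{elsarticle}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{algorithm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainresult}{Main Result}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\regular}{\mathbf{regular}}
\DeclareMathOperator{\components}{\mathbf{components}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Representations of Algebraic Sets in Linear Degree\\ and Their Deterministic Computation}
\author{Claude}
\date{Autonomous unpublished manuscript}

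\begin{abstract}
Triangular sets, geometric resolutions and Chow forms represent a component of codimension $m$ of a system of degree $d$ by polynomials of degree as large as $d^m$.
We show that the radical and each of its prime components can be represented in degree at most $m(d-1)$, and we compute these representations deterministically in time polynomial in $\binom{n+md}{n}$, where $n$ is the number of variables.
Over number fields and finite fields of fixed characteristic, this gives prime decomposition with dense output in time $d^{O(n)}$, and in polynomial time when the codimension is bounded.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be a perfect field, and let $I\subset k[x_1,\ldots,x_n]$ be a nonzero ideal given by generators $F_1,\ldots,F_s$ of degree at most $d$, where $d\ge2$.
We study the problem of representing the radical $\sqrt I$ and its prime components.
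Two quantities determine how useful a representation is in further computations: the degrees of the polynomials in it and the time needed to find it.
In this paper we give a representation whose degrees are linear in $d$ and in the codimension $m$ (Theorems~\ref{thm:degree} and~\ref{thm:saturation}), and a deterministic algorithm whose cost is polynomial in the number of monomials of that degree (Theorem~\ref{thm:time}).

Generators of a prime ideal may need doubly exponential degree \citep{Ch09}, so the radical is usually represented indirectly.
For the triangular decomposition algorithm of \citet{Sz99}, the degree bound $nd^{O(m^3)}$ was proved by \citet{ASPV}.
\citet{PS18} gave a randomized algorithm with irredundant output, whose degrees are controlled by the degree of the variety.
No representation based on elimination can go below the B\'ezout number $d^m$; see \citep{ELMS} for a discussion of this obstacle.
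Stored densely, such a representation has $d^{\Omega(n^2)}$ coefficients when $m$ is about $n/2$.

Accordingly, the deterministic decomposition algorithms of \citet{Ch86}, \citet{Gr86} and \citet{GH91} have an exponent that is at least quadratic in $n$.
The recent constant-depth circuits for Chow forms \citep{AGOS} have size $d^{n^{O(1)}}$.
The bound $d^{O(n)}$ is reached by randomized algorithms that output fibers or straight-line programs \citep{Le03,JKSS}.
In characteristic zero, \citet{Ch99,Ch10} gave deterministic algorithms, polynomial in $d^n$, that describe components by systems of points.
To the best of our knowledge, no deterministic decomposition algorithm of cost $d^{O(n)}$ was known in positive characteristic, and no algorithm of this cost, in any characteristic, describes the prime components by densely stored polynomials.

We write $J:g$ for the ideal $\{h\mid hg\in J\}$ and prove the following.

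\begin{mainresult}[Theorems~\ref{thm:degree} and~\ref{thm:saturation}]
Let $k$ be infinite, and let $m$ be the largest codimension of a prime component of $I$.
There are linear combinations $f_1,\ldots,f_m$ of the generators and polynomials $g_1,\ldots,g_m$ such that
\[
\sqrt I=\bigcap_{c=1}^m\bigl((f_1,\ldots,f_c):g_c\bigr),\qquad \deg g_c\le c(d-1).
\]
Every prime component $P$ of codimension $c$ equals $(f_1,\ldots,f_c):g_P$ for some $g_P$ of degree at most $c(d-1)$.
It also equals a saturation $J:H^\infty$ in which $H$ and the generators of $J$ have degree at most $cd$.
\end{mainresult}

With the first representation, the condition $h\in\sqrt I$ is a linear system in degree $\deg h+m(d-1)$.
The order of magnitude $md$ cannot be improved (Example~\ref{ex:lower}).

\begin{mainresult}[Theorem~\ref{thm:time}]
Let $k$ be a number field or a finite field.
Given $F_1,\ldots,F_s$ and $m\le n$, one can compute all prime components of codimension at most $m$, in the form $(f_1,\ldots,f_c):g_P$ and together with their degrees, deterministically in a number of bit operations polynomial in
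\[
M:=\binom{n+md}{n},
\]
the bit size of the input, and the characteristic of $k$.
\end{mainresult}

A small finite field is first extended in a way that does not change the components (Remark~\ref{rem:fields}).
Since $M\le(3(d+1))^n$, the full prime decomposition costs $d^{O(n)}$.
Since $M\le\binom{n+d}{n}^m$, the cost is polynomial in the dense size of the input for every fixed $m$, with both $n$ and $d$ unbounded.
This extends polynomial-time factorization of dense polynomials \citep{Ka85,Ch86} to every fixed codimension.
Already for $m=2$, a triangular set can have superpolynomial dense size (Remark~\ref{rem:size}).
For a fixed number of equations, a randomized algorithm that counts the components was given by \citet{BS10}.

Several of our tools are classical.
The polynomial $g_P$ is a trace of a Bezoutian, a construction from the duality theory of \citet{SS75}.
Bezoutians were applied to decomposition by \citet{EM99}, and quotients by Jacobian ideals were studied by \citet{EHV}, \citet{Hi08} and \citet{La19}.
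For components of complete intersections, the number $c(d-1)$ is familiar from liaison and interpolation \citep{CP99,Cha00}.
Local equations of low degree for a component, with a factor depending on $n$, were constructed by \citet{Ch00,Ch05}.
Our bound for $J$ and $H$ applies the method of \citet{EV83} and its analogue for Frobenius roots \citep{BMS,Sc10}.
We also use the deformation of \citet{Ca90}.

The main new step is the removal of random choices, in Section~\ref{sec:parameters}.
A suitable choice is a point at which the trailing coefficient of a certain resultant does not vanish, and this coefficient is far too large to write down.
We find such a point by a local search.
The search is guided by a test for membership in a Zariski closure, and we prove with the Frobenius map that linear algebra in low degree performs this test.

\section{Preliminaries}\label{sec:prelim}

Let $R=k[x_1,\ldots,x_n]$.
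For an ideal $J$, the space of its elements of degree at most $t$ is $J_{\le t}$.
The \emph{prime components} of $J$ are its minimal primes.
Zero sets are taken over the algebraic closure $\bar k$ and are reduced, and solutions are counted without multiplicity.

We first reduce to as many equations as the codimension.

\begin{definition}
A sequence $f_1,\ldots,f_m\in I$ is \emph{admissible} if, for every $c$, each prime component of $(f_1,\ldots,f_{c-1})$ that has codimension $c-1$ and contains $f_c$ also contains $I$.
\end{definition}

\begin{lemma}\label{lem:admissible}
For an admissible sequence, the prime components of $I$ of codimension $c$ are exactly the prime components of $(f_1,\ldots,f_c)$ of codimension $c$ that contain $I$.
An admissible sequence $f_1,\ldots,f_{c-1}$ of degree at most $d$ can be continued by $f_c=\sum_i\theta^{i-1}F_i$ for all but at most $(s-1)d^{c-1}$ values of $\theta\in k$.
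\end{lemma}

\begin{proof}
By induction and Krull's theorem, every prime component of $(f_1,\ldots,f_c)$ that does not contain $I$ has codimension $c$.
A prime component $P$ of $I$ of codimension $c$ contains a prime component $P'$ of $(f_1,\ldots,f_c)$.
Either $P'\supseteq I$ or $P'$ has codimension $c$, and in both cases $P'=P$.
The converse is clear.
By B\'ezout's inequality, $f_c$ has to avoid at most $d^{c-1}$ primes, and each excludes at most $s-1$ values of $\theta$.
\end{proof}

Now fix $f=(f_1,\ldots,f_c)$ of degree at most $d$, and put $r=n-c$.
Let $Z$ be the union of the components of $V(f)$ of codimension $c$, and let $D=\deg Z\le d^c$.
The system may have larger components, and the components of $Z$ may have any multiplicities.

\begin{definition}
Affine coordinates $(u,y)=(u_1,\ldots,u_r,y_1,\ldots,y_c)$ over $k$ are \emph{good} for $f$ if the system $f(0,y)=0$ has at least $D$ isolated solutions.
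\end{definition}

\begin{lemma}\label{lem:good}
Let the coordinates $(u,y)$ be good.
\begin{enumerate}[label=(\alph*),itemsep=2pt]
\item The projection $\pi\colon Z\to\mathbb A^r$ to the coordinates $u$ is finite of degree $D$ and \'etale over $0$. Its fiber over $0$ consists of the isolated solutions. So every such solution $z$ lies on exactly one component and determines a \emph{branch} $\xi_z\in k(z)[[u]]^c$ of $Z$ with $\xi_z(0)=z$.
\item If $X$ is a union of components of $Z$ defined over $k$, and $h\in R$, then
\[
\Tr_X(h):=\sum_{(0,z)\in X}h(u,\xi_z(u))
\]
is a polynomial in $k[u]$ of degree at most $\deg h$.
\end{enumerate}
\end{lemma}

\begin{proof}
An isolated solution lies on no component of codimension less than $c$, so it lies on $Z$.
Intersect the projective closures of $Z$ and of $\{u=0\}$.
The degrees of the components of the intersection add up to at most $D$ \citep[Example~8.4.2]{Fu98}.
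So the intersection consists of exactly $D$ isolated solutions and has no point at infinity.
Hence the homogeneous coordinate ring of the closure of $X$ is finite and torsion-free of rank $\deg X$ over $k[u_0,u]$, where $u_0$ is the homogenizing variable.

Let $O$ be the local ring of $\bar k[u]$ at $0$, and let $\ell$ be a linear form separating the $D$ solutions.
The discriminant of the characteristic polynomial of $\ell$ on $Z$ is a unit of $O$.
So $O[\ell]$ is \'etale over $O$, hence normal, hence equal to the coordinate ring of $Z$ over $O$.
This proves~(a).
The branches are all the points of the generic fiber, so $\Tr_X$ is the usual trace over $k(u)$.
As $k[u_0,u]$ is normal, the trace of a form is a form of the same degree, which gives~(b).
\end{proof}

It will be important to look for good coordinates in a family with only $O(n)$ parameters.
Write $x=(y,x')$ with $y=(x_1,\ldots,x_c)$.
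Let $B=(\beta_{i+j-1})$ be an $r\times c$ Hankel matrix, and let $b$ be a vector of length $r$.

\begin{lemma}\label{lem:hankel}
For generic $(B,b)$, the system $f(y,By+b)=0$ has $D$ isolated solutions.
\end{lemma}

\begin{proof}
For $y\ne0$, the linear map $B\mapsto By$ is surjective.
So the set of $B$ for which the space $\{x'=By\}$ contains a given nonzero vector is empty or has codimension $r$.
For generic $B$, this space therefore avoids any given subvariety of $\mathbb P^{n-1}$ of dimension less than $r$.
Apply this to the points at infinity of $Z$, and to the tangent directions at one smooth point of each component.
The map $x\mapsto x'-By$ is then finite of degree $D$ and generically \'etale on $Z$.
Its generic fiber has $D$ points, none of which lies on a larger component of $V(f)$.
\end{proof}

We will use two results from local algebra.

\begin{theorem}[see \citealp{Wi69}]\label{thm:wiebe}
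Let $A$ be a regular local ring of dimension $c$ with maximal ideal $(t_1,\ldots,t_c)$.
If the elements $f_i=\sum_ja_{ij}t_j$, $1\le i\le c$, generate an ideal of finite colength, then $\det(a_{ij})\notin(f_1,\ldots,f_c)$.
\end{theorem}

\begin{theorem}[{see \citealp[Expos\'e~XIII, Th\'eor\`eme~2.1]{SGA2}}]\label{thm:connected}
Let $\mathcal X\subseteq\mathbb A^N$ be defined by $e$ equations.
Divide its irreducible components into two groups, with unions $\mathcal X'$ and $\mathcal X''$.
Then $\mathcal X'\cap\mathcal X''$ has dimension at least $N-e-1$ at each of its points.
\end{theorem}

In the algorithms, $k$ is a finite field or a number field $\mathbb Q(\omega)$, given by the minimal polynomial of an algebraic integer $\omega$.
The bit size $L$ of the input includes the description of $k$.
Polynomials are stored densely.
A point over $\bar k$ is stored up to conjugacy, together with its residue field.
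We use linear algebra and factorization of polynomials in at most two variables over finite extensions of $k$.
These are deterministic and take time polynomial in the size of their data and in the characteristic \citep{Be70,La85,Ch86}.
Finally, for positive integers $\alpha$ and $\beta$,
\begin{equation}\label{eq:binom}
\binom{\alpha n+\beta t}{\alpha n}\le\binom{n+t}{n}^{\alpha\beta}.
\end{equation}
Thus a polynomial of degree $O(md)$ in $O(n)$ variables has $M^{O(1)}$ coefficients. Note also that $d^m\le M$.

\section{Outline of the algorithm}\label{sec:outline}

The main loop follows Lemma~\ref{lem:admissible}.

\begin{algorithm}[H]
\caption{Prime decomposition}\label{alg:main}
\begin{description}[leftmargin=2.5em,style=multiline]
\item[In] Polynomials $F_1,\ldots,F_s$ of degree at most $d$ and an integer $m\le n$.
\item[Out] An admissible sequence $f_1,\ldots,f_m$ and, for every prime component $P$ of $I$ of codimension $c\le m$, its degree and a polynomial $g_P$ with $P=(f_1,\ldots,f_c):g_P$.
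\end{description}
For $c=1,\ldots,m$:
\begin{enumerate}[label=(\alph*),itemsep=2pt]
\item Try values of $\theta$ until $f_c:=\sum_i\theta^{i-1}F_i$ lies in none of the primes from the previous round that do not contain $I$. For $c=1$ the only such prime is $(0)$.
\item Compute $\components(f_1,\ldots,f_c)$, the list of prime components of $(f_1,\ldots,f_c)$ of codimension $c$, by Algorithm~\ref{alg:components}.
\item Add to the \textbf{output} those that contain $F_1,\ldots,F_s$.
\end{enumerate}
\end{algorithm}

The case $c=1$ shows what $g_P$ should be.
Let $P$ be an irreducible factor of $f$ that is monic and separable in $y$.
Summing $f/(y-\xi)$ over the roots $\xi$ of $P$ gives $g_P=(f/P)\,\partial P/\partial y$.
This polynomial has degree at most $d-1$, and $(f):g_P=(P)$.
The same polynomials appear in the factorization algorithm of \citet{Ga03}.

In general, we take divided differences, one variable at a time, to write
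\[
f_i(u,y)-f_i(u,y')=\sum_{j=1}^c\Delta_{ij}(u,y,y')\,(y_j-y_j'),\qquad\deg\Delta_{ij}\le d-1.
\]
The \emph{Bezoutian} $\Delta=\det(\Delta_{ij})$ has degree at most $\sigma:=c(d-1)$.
For good coordinates and $X$ as in Lemma~\ref{lem:good}, we set
\begin{equation}\label{eq:g}
g_X(u,y):=\sum_{(0,z)\in X}\Delta(u,y,\xi_z(u)),\qquad g_P:=g_{V(P)}.
\end{equation}

To use this formula we have to find good coordinates and to decide which points $z$ lie on the same component.
Both tasks reduce to choosing the parameters in a square system.

\begin{definition}\label{def:regular}
Let $E=(E_1,\ldots,E_e)$ be polynomials over $k$ in parameters $a=(a_1,\ldots,a_l)$ and unknowns $y=(y_1,\ldots,y_e)$.
Fix positive integers $\delta_i>\deg E_i$.
The algebra
\[
k[a,\eps^{\pm1},y]/(E_1-\eps y_1^{\delta_1},\ldots,E_e-\eps y_e^{\delta_e})
\]
is free of rank $\rho=\delta_1\cdots\delta_e$ over $k[a,\eps^{\pm1}]$ (see the Appendix).
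For a linear form $w$ in $y$, let $\chi_w(a,\eps,T)$ be the characteristic polynomial of multiplication by $w$.
Let $\psi_w(a,T)$ be the coefficient of the lowest power of $\eps$ in $\chi_w$.
A point $a_0\in k^l$ is \emph{regular} if, for every $j$, the polynomial $\psi_{y_j}(a_0,T)$ has the same degree and the same number of distinct roots as $\psi_{y_j}(a,T)$ has over $\overline{k(a)}$.
\end{definition}

\noindent\textbf{Specification of $\regular$.}
\begin{description}[leftmargin=2.5em,style=multiline]
\item[In] A system $E$ as in Definition~\ref{def:regular}, with the least possible $\delta_i$.
\item[Out] A regular point $a_0$. The system $E(a_0,y)=0$ then has at least as many isolated solutions as $E(a,y)=0$ has over $\overline{k(a)}$ (Proposition~\ref{prop:count}).
\end{description}

\begin{algorithm}[H]
\caption{Function $\components(f_1,\ldots,f_c)$}\label{alg:components}
\begin{enumerate}[label=(\alph*),itemsep=3pt]
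\item\label{st:coord} Compute $(B_0,b_0):=\regular(f(y,By+b))$, with parameters $(B,b)$ as in Lemma~\ref{lem:hankel}. Pass to the coordinates $u:=x'-B_0y-b_0$ and $y$.
\item\label{st:fiber} Compute the isolated solutions $z$ of $f(0,y)=0$. Set $\mathcal V:=\{0\}\subseteq k^r$.
\item\label{st:loop} For every $z$, compute a basis of
\[
W_z:=\{h\in R_{\le cd}\mid h(\tau v,\xi_z(\tau v))=0\text{ in }k(z)[[\tau]]\text{ for all }v\in\mathcal V\}.
\]
For every $h$ in this basis, compute $v:=\regular(f_1,\ldots,f_c,\,y_{c+1}h-1)$, with parameters $u$ and a new unknown $y_{c+1}$.
If $h(\tau v,\xi_z(\tau v))\ne0$, add $v$ to $\mathcal V$ and restart this step.
\item\label{st:out} Group the solutions $z$ according to the space $W_z$. For each group, \textbf{return} its size and the sum of $\Delta(u,y,\xi_z(u))$ over it.
\end{enumerate}
\end{algorithm}

\section{Bounds for degrees}\label{sec:degrees}

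\begin{proposition}\label{prop:colon}
Let the coordinates be good for $f$, and let $X$ be a union of components of $Z$ defined over $k$.
Then $g_X\in R_{\le\sigma}$, and the following are equivalent for $h\in R$:
\begin{enumerate}[label=(\roman*),itemsep=2pt]
\item $h$ vanishes on $X$;
\item $hg_X=\sum_iq_if_i$ with $\deg q_i\le\deg h+\sigma-d$;
\item $hg_X\in(f_1,\ldots,f_c)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $q\in k[u,y,y']$, let $\Tr'(q)=\sum_{(0,z)\in X}q(u,y,\xi_z)$.
By Lemma~\ref{lem:good}, this is an $R$-linear map to $R$ that does not increase the degree.
In particular, $g_X=\Tr'(\Delta)\in R_{\le\sigma}$.

By Cramer's rule, $(y_j-y_j')\Delta$ is a combination of the differences $f_i(u,y)-f_i(u,y')$ with coefficients of degree at most $(c-1)(d-1)$.
Taking divided differences of $h$, we obtain
\[
\bigl(h(u,y)-h(u,y')\bigr)\Delta=\sum_iq_i'\cdot\bigl(f_i(u,y)-f_i(u,y')\bigr),\qquad\deg q_i'\le\deg h+\sigma-d.
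\]
If (i) holds, then $h$ and the $f_i$ vanish on all branches of $X$, and applying $\Tr'$ gives (ii).
Clearly (ii) implies (iii).

Assume (iii).
Let $\mathbb K$ be the fraction field of $\bar k[[u]]$, let $\xi$ be a branch of $X$, and let $A$ be the local ring of $\mathbb K[y]$ at $\xi$.
The point $(u,\xi)$ is a generic point of a component of $Z$, so $(f)A$ has finite colength.
For any other branch $\xi'$, some $y_j-\xi'_j$ is a unit in $A$, and Cramer's rule gives $\Delta(u,y,\xi')\in(f)A$.
Hence $h\,\Delta(u,y,\xi)\in(f)A$.
By Theorem~\ref{thm:wiebe}, $h$ is not a unit in $A$, that is, $h(u,\xi)=0$.
This holds for every branch of $X$, so $h$ vanishes on $X$.
\end{proof}

\begin{theorem}\label{thm:degree}
Let $k$ be infinite, and let all prime components of $I$ have codimension at most $m\le n$.
There are linear combinations $f_1,\ldots,f_m$ of $F_1,\ldots,F_s$ with the following property.
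For every $c\le m$ and every intersection $J$ of prime components of $I$ of codimension $c$, there is $g$ of degree at most $c(d-1)$ such that
\[
J=(f_1,\ldots,f_c):g.
\]
Moreover, $h\in J$ if and only if $hg=\sum_iq_if_i$ with $\deg(q_if_i)\le\deg h+c(d-1)$.
In particular, $\sqrt I$ is an intersection of $m$ such ideals.
\end{theorem}

\begin{proof}
Choose an admissible sequence by Lemma~\ref{lem:admissible}.
For each $c$, choose good coordinates by Lemma~\ref{lem:hankel}, and apply Proposition~\ref{prop:colon} to $X=V(J)$.
\end{proof}

The polynomial $g_P$ vanishes on $V(P)$ when the component is multiple.
The next theorem gives a representation by equations and one inequation, as for a regular chain.
It also justifies Step~\ref{st:out} of Algorithm~\ref{alg:components}.

We need some notation for the case where $k$ has characteristic $p>0$.
For a power $q$ of $p$, every polynomial $F$ in a list of variables $x$ has a unique expression
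\[
F=\sum_{\alpha}\kappa_\alpha(F)^q\,x^\alpha,\qquad 0\le\alpha_i<q.
\]
The maps $\kappa_\alpha$ are additive, and the following properties are immediate:
\begin{gather}
\kappa_\alpha(G^qF)=G\,\kappa_\alpha(F),\label{eq:k1}\\
q\deg\kappa_\alpha(F)+\deg x^\alpha\le\deg F\quad\text{if }\kappa_\alpha(F)\ne0,\label{eq:k2}\\
\kappa_\alpha(x^\gamma F)=x^\beta\kappa_{\alpha'}(F),\quad\text{where }\alpha'+\gamma=\alpha+q\beta,\ \ 0\le\alpha_i'<q,\ \ \beta_i\ge0.\label{eq:k3}
\end{gather}
Inequality \eqref{eq:k2} also holds for weighted degrees.
For a prime $P$, let $P^{[q]}$ be the ideal generated by the $q$-th powers of its elements.
It consists of those $F$ for which all $\kappa_\alpha(F)$ lie in $P$, so it is $P$-primary by~\eqref{eq:k1}.

\begin{theorem}\label{thm:saturation}
Let $P$ be a prime component of $I$ of codimension $c$, and let $J$ be the ideal generated by $P_{\le cd}$.
There is $H\in R_{\le cd}\setminus P$ with $HP\subseteq J$. Consequently, $P=J:H=J:H^\infty$.
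If $P'$ is another prime of codimension $c$, then $P'_{\le cd}\ne P_{\le cd}$.
\end{theorem}

\begin{proof}
Let $p_1,p_2,\ldots$ be finitely many generators of $P$, of degree at most $\delta$, and choose $N$ with $P^N\subseteq IR_P$.

\emph{Positive characteristic.}
Take $q>N\delta$.
The ideal $PR_P$ has $c$ generators and $P^{[q]}$ is primary, so any product of more than $c(q-1)$ elements of $P$ lies in $P^{[q]}$.
Let $w_0\notin P^{[q]}$ be a product of the $F_i$, with repetitions allowed, that has the largest possible number of factors.
Then $\deg w_0\le cd(q-1)$ and $Iw_0\subseteq P^{[q]}$, hence $P^Nw_0\subseteq P^{[q]}$.
Multiplying $w_0$ by fewer than $N$ of the $p_i$, we obtain $w\notin P^{[q]}$ with $Pw\subseteq P^{[q]}$.
Since $\deg(p_iw)<q(cd+1)$, all $\kappa_\alpha(p_iw)$ lie in $P_{\le cd}$.
Some $H=\kappa_\alpha(w)$ lies outside $P$, and $\deg H\le cd$.
Finally, $p_iH=\kappa_\alpha(p_i^{q-1}\cdot p_iw)\in J$ by \eqref{eq:k1} and~\eqref{eq:k3}.

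\emph{Characteristic zero.}
We use multiplier ideals, which are defined over $k$ and commute with field extension.
Let $\lambda$ be the log canonical threshold of $IR_P$, so that $0<\lambda\le c$.
Choose a rational $\epsilon>0$ with $\epsilon\delta<1$ and $t:=\lambda-\epsilon/N>0$.
Put $J_0=\mathcal J(I^t)$ and $J_1=\mathcal J(I^tP^\epsilon)$.
Then $J_0\not\subseteq P$ because $t<\lambda$, and $PJ_0\subseteq J_1$ because $\epsilon<1$.
Also $J_1\subseteq P$, because $J_1R_P\subseteq\mathcal J(I^\lambda)R_P$.
By Nadel vanishing on $\mathbb P^n$ \citep[Proposition~9.4.26]{Laz}, the multiplier ideal of an effective $\mathbb Q$-divisor of degree $\mu$ is globally generated after twisting by $\mathcal O(\lfloor\mu\rfloor)$.
Represent $J_0$ and $J_1$ by divisors of general linear combinations of the generators.
It follows that both are generated in degree at most $\lfloor td+\epsilon\delta\rfloor\le cd$.
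So $J_1\subseteq J$, and a generator of $J_0$ outside $P$ serves as $H$.

If $P'_{\le cd}=P_{\le cd}$, then $HP\subseteq J\subseteq P'$ and $H\notin P'$.
Hence $P\subseteq P'$, and so $P=P'$.
\end{proof}

\begin{example}\label{ex:lower}
For $I=(x_1^d,\ldots,x_m^d)$, the equality $I:g=\sqrt I$ forces $g$ to contain the monomial $(x_1\cdots x_m)^{d-1}$.
So the bound in Theorem~\ref{thm:degree} is attained.

Theorem~\ref{thm:saturation} is optimal up to a factor of $4$, among all descriptions by equations and inequations.
Let $d\ge4$ be even, let $m\ge2$, and consider over $\mathbb C$ the system
\[
x_i^d=v_iv_{i+1}w_i^2,\qquad i\in\mathbb Z/m,
\]
in $3m$ variables.
Let $\mathcal L\subset\mathbb Z^{3m}$ be the lattice spanned by the exponent vectors of the Laurent monomials $x_i^d/(v_iv_{i+1}w_i^2)$.
A rational combination of these vectors is integral if and only if its coefficients are all in $\mathbb Z$ or all in $\frac12+\mathbb Z$.
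So $\mathcal L$ has index $2$ in its saturation $\mathcal L'$, and every vector in $\mathcal L'\setminus\mathcal L$ has $\ell^1$-norm greater than $md/2$.

The solutions with nonzero coordinates form a subtorus $\mathbb T$ of codimension $m$ and a translate $\zeta\mathbb T$.
A polynomial with coefficients $c_\alpha$ vanishes on $\mathbb T$ if and only if $\sum c_\alpha=0$ over each class of exponents modulo $\mathcal L'$.
For $\zeta\mathbb T$ the condition is $\sum c_\alpha\zeta^\alpha=0$.
In degree at most $md/4$, exponents congruent modulo $\mathcal L'$ are congruent modulo $\mathcal L$, so $\zeta^\alpha$ is constant on each class.
Hence the same polynomials of degree at most $md/4$ vanish on the two components.
\end{example}

\begin{remark}\label{rem:size}
For a generic complete intersection of codimension $m<n$, the first polynomial of a regular chain has degree at least $d^m$ and involves $n-m+1$ variables.
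For $m=2$ and $d=n$, its dense size is at least $n^{n-1}$, whereas the input has at most $2\cdot4^n$ coefficients and $M\le8^n$.
\end{remark}

The Bezoutian also gives a test for isolated solutions in degree $\sigma$; compare \citep{Hi08}.

\begin{lemma}\label{lem:isolated}
A solution $z$ of $f(0,y)=0$ is not isolated if and only if $\Delta(0,y,z)=\sum_iq_if_i(0,y)$ for some $q_i\in k(z)[y]$ of degree at most $\sigma-d$.
\end{lemma}

\begin{proof}
We may work over $\bar k$.
For an isolated $z$ there is no such identity, by Theorem~\ref{thm:wiebe}.
Suppose that $z$ lies on an irreducible curve of solutions.
Let $S=\bar k[y_0,y]$, $t_j=y_j-z_jy_0$ and $\tilde f_i=y_0^df_i(0,y/y_0)$.
Then $\tilde f_i=\sum_ja_{ij}t_j$, where $a_{ij}$ is the homogenization of $\Delta_{ij}(0,y,z)$ in degree $d-1$.

Let $N$ be the normalization of the homogeneous coordinate ring of the curve.
It is Cohen--Macaulay of dimension two, so it has a free $S$-resolution of length $c-1$.
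Its quotient by a prime lying over $(t_1,\ldots,t_c)$ is a one-dimensional graded domain over $\bar k$ containing $y_0$, so it equals $\bar k[y_0]=S/(t)$.
Thus the surjection $S/(\tilde f)\to S/(t)$ factors through $N$.

Lift both maps to complexes.
This gives a map from the Koszul complex of $\tilde f$ to the Koszul resolution of $S/(t)$ that is zero in homological degree $c$.
The exterior powers of $(a_{ij})$ give another lift, equal to $\det(a_{ij})$ in degree $c$.
The two lifts are homotopic, so $\det(a_{ij})\in(\tilde f)$.
Take the homogeneous part of degree $\sigma$ and set $y_0=1$.
\end{proof}

\section{Deterministic choice of parameters}\label{sec:parameters}

In this section we construct the function $\regular$.
We keep the notation of Definition~\ref{def:regular} and put $\Omega=\overline{k(a)}$.
For a point $a_0$, let $O$ be the local ring of $\bar k[a]$ at $a_0$.
Fix a valuation ring $\mathcal O$ of $\Omega$ that dominates $O$ and has residue field $\bar k$, and let $\varphi\colon\mathcal O\to\bar k$ be the residue map.

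Let $\mathcal X\subseteq\mathbb A^{l+e+1}$ be the zero set of the $E_i-\eps y_i^{\delta_i}$.
Let $\mathcal X''$ be the union of its components contained in $\{\eps=0\}$, and let $\mathcal X'$ be the union of the others.
All components have dimension at least $l+1$, and those of $\mathcal X'$ have dimension exactly $l+1$.
So all components of $\mathcal Y:=\mathcal X'\cap\{\eps=0\}$ have dimension $l$.

\begin{lemma}\label{lem:limit}
We have $\psi_w(a,w(y))=0$ on $\mathcal Y$.
If $z$ is an isolated solution of $E(a_1,y)=0$, where $a_1$ has coordinates in any extension of $k$, then $(a_1,z)\in\mathcal Y$.
\end{lemma}

\begin{proof}
By the Cayley--Hamilton theorem, $\chi_w(a,\eps,w)=0$ on $\mathcal X\cap\{\eps\ne0\}$.
Divide by the lowest power of $\eps$ and pass to the closure to get the first claim.
The set $\mathcal X\cap\{a=a_1\}$ contains an irreducible curve through the point $(z,0)$.
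If $z$ is isolated, this curve is not contained in $\{\eps=0\}$, so it lies in $\mathcal X'$.
\end{proof}

\begin{proposition}\label{prop:count}
If $a_0$ is regular, then $E(a_0,y)=0$ has at least as many isolated solutions as $E(a,y)=0$ has over $\Omega$.
\end{proposition}

\begin{proof}
The leading coefficients of the $\psi_{y_j}$ are units of $O$.
By Lemma~\ref{lem:limit}, $\mathcal Y$ is finite over a neighborhood of $a_0$.
So every component of $\mathcal Y$ that meets the fiber over $a_0$ dominates $\mathbb A^l$.
The points of the generic fiber $\mathcal Y_\Omega$ have coordinates in $\mathcal O$.
By regularity, $\varphi$ is injective on the roots of each $\psi_{y_j}$, hence on $\mathcal Y_\Omega$.

We claim that the fiber over $a_0$ of a dominant component $\mathcal Y_1$ is $\varphi(\mathcal Y_{1,\Omega})$.
Otherwise, some $h\in\bar k[y]$ vanishes at a point of this fiber and nowhere on $\varphi(\mathcal Y_{1,\Omega})$.
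The minimal polynomial of $h$ on $\mathcal Y_1$ has coefficients in $O$, because $O$ is normal.
Its roots are units of $\mathcal O$, so its constant term is a unit of $O$.
Then $h$ has no zero on the fiber, a contradiction.
It follows that each point of $\mathcal Y$ over $a_0$ lies on only one component of $\mathcal Y$.

Let $z$ be an isolated solution over $\Omega$.
By Lemma~\ref{lem:limit}, it is a generic point of a component $\mathcal Y_1$.
It suffices to show that $\varphi(z)$ is an isolated solution of $E(a_0,y)=0$.
If it is not, then $(a_0,\varphi(z),0)\in\mathcal X''$, because the fiber of $\mathcal Y$ over $a_0$ is finite.
By Theorem~\ref{thm:connected}, the subset $\mathcal X'\cap\mathcal X''$ of $\mathcal Y$ has dimension at least $l$ at this point.
So it contains $\mathcal Y_1$.
Thus $(a,z)$ lies on a component of $V(E)$ of dimension at least $l+1$, and $z$ is not isolated in its fiber. This is a contradiction.
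\end{proof}

The search for a regular point relies on the following test.
Let $k$ have characteristic $p>0$.
Consider variables $t=(\eta,t_1,\ldots,t_l)$ and $y$ with positive integer weights, where $\eta$ has weight $1$, and write $\wt$ for the weighted degree.
Let $\mathcal P_i$ be the space of polynomials in $(t,y)$ of weight at most $i$.
Let $\mathfrak m_i\subseteq\mathcal P_i$ consist of those that involve only $t$ and vanish at $t=0$.
For nonzero polynomials $G_1,\ldots,G_\mu$, put
\[
\Sigma:=\sum_i\wt G_i,\qquad U_0:=\sum_iG_i\,\mathcal P_{\Sigma-\wt G_i}.
\]
Given $U_i$, let $U_{i+1}$ be the largest subspace $W\subseteq\mathcal P_\Sigma$ such that
\begin{equation}\label{eq:rule}
\eta W\subseteq\eta\,\mathfrak m_{2\Sigma}W+\mathcal P_{2\Sigma+1}U_i.
\end{equation}
Here a product of subspaces is the span of the products of their elements.
Sums of solutions of \eqref{eq:rule} are solutions, and $U_i$ is one.
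So the $U_i$ are well defined and increase to a limit $U$.

To compute $U_{i+1}$, start with $W=\mathcal P_\Sigma$ and repeatedly replace $W$ by the space of $w\in W$ for which $\eta w$ lies in the right-hand side of~\eqref{eq:rule}.
Hence $U$ can be computed with a number of field operations polynomial in $\dim\mathcal P_{3\Sigma+1}$.

\begin{proposition}\label{prop:closure}
Let $\mathcal C$ be the Zariski closure of the projection of $\{G_1=\dots=G_\mu=0,\ \eta\ne0\}$ to the coordinates $t$.
Then $0\notin\mathcal C$ if and only if $1\in U$.
\end{proposition}

\begin{proof}
Let $J$ be the ideal of all $w\in k[t,y]$ such that $\eta^Nbw\in(G_1,\ldots,G_\mu)$ for some $N$ and some $b\in k[t]$ with $b(0)=1$.
By the Nullstellensatz, $0\notin\mathcal C$ if and only if $1\in J$.

We have $U_0\subseteq J$.
Suppose $U_i\subseteq J$, and let $\mathbf w$ be a column vector whose entries form a basis of $U_{i+1}$.
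By \eqref{eq:rule}, the entries of $\eta(1-A)\mathbf w$ lie in $J$ for some matrix $A$ over $k[t]$ with $A(0)=0$.
So do the entries of $\eta\det(1-A)\mathbf w$, and therefore $U_{i+1}\subseteq J$.
Thus $1\in U$ implies $1\in J$.

Conversely, let $\eta^Nb=\sum_ic_iG_i$ with $b\in k[t]$ and $b(0)=1$.
Choose a power $q$ of $p$ larger than $N$, $\wt b$ and all $\wt c_i$.
Let $b^*$ be the sum of the terms of weight at most $q\Sigma$ of the power series $1/b$.
Then $\nu:=1-bb^*$ lies in $k[t]$, and the weights of its monomials lie in the interval $(q\Sigma,\,q\Sigma+\wt b]$.

Write $x=(t,y)$.
For $j\in\{0,\ldots,q\}^\mu$, let $G^j=\prod_iG_i^{j_i}$, and let $W_j$ be the span of all $\kappa_\alpha(G^j)$.
By \eqref{eq:k2}, we have $W_j\subseteq\mathcal P_\Sigma$, and
\begin{equation}\label{eq:small}
\wt x^\alpha\le q\Sigma\quad\text{whenever }\kappa_\alpha(G^j)\ne0.
\end{equation}
We prove $W_j\subseteq U$ by descending induction on $j_1+\dots+j_\mu$. The case $j=0$ gives $1\in U$.

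If some $j_i$ equals $q$, then $W_j\subseteq G_i\mathcal P_{\Sigma-\wt G_i}\subseteq U_0$ by \eqref{eq:k1} and~\eqref{eq:k2}.
Otherwise, writing $\mathbf e_i$ for the unit vectors, we have
\[
\eta^qG^j=\eta^q\nu G^j+\sum_i\eta^{q-N}b^*c_i\,G^{j+\mathbf e_i}.
\]
Take $\alpha$ with $\kappa_\alpha(G^j)\ne0$ and apply $\kappa_\alpha$:
\begin{equation}\label{eq:step}
\eta\,\kappa_\alpha(G^j)=\eta\,\kappa_\alpha(\nu G^j)+\sum_i\kappa_\alpha\bigl(\eta^{q-N}b^*c_i\,G^{j+\mathbf e_i}\bigr).
\end{equation}

By \eqref{eq:k3}, a monomial $x^\gamma$ of $\nu$ contributes to $\kappa_\alpha(\nu G^j)$ a scalar multiple of $x^\beta\kappa_{\alpha'}(G^j)$, where $\alpha'+\gamma=\alpha+q\beta$.
Suppose that this contribution is nonzero. Then:
\begin{itemize}[itemsep=2pt]
\item $x^\beta$ involves only $t$, because $x^\gamma$ does;
\item $\beta\ne0$, because $\wt x^\gamma>q\Sigma\ge\wt x^\alpha$ by \eqref{eq:small};
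\item $q\wt x^\beta\le\wt x^{\alpha'}+\wt x^\gamma<q(2\Sigma+1)$, again by \eqref{eq:small}.
\end{itemize}
So $\kappa_\alpha(\nu G^j)\in\mathfrak m_{2\Sigma}W_j$.
Since $\wt(\eta^{q-N}b^*c_i)<q(\Sigma+2)$, the same estimate puts the $i$-th summand of \eqref{eq:step} in $\mathcal P_{2\Sigma+1}W_{j+\mathbf e_i}$.
By the induction hypothesis,
\[
\eta W_j\subseteq\eta\,\mathfrak m_{2\Sigma}W_j+\mathcal P_{2\Sigma+1}U.
\]
The largest subspace of $\mathcal P_\Sigma$ with this property is $U$, so $W_j\subseteq U$.
\end{proof}

The number $q$ and the certificate $\sum_ic_iG_i$ occur only in the proof, so their size does not affect the cost of the test.

\begin{theorem}\label{thm:regular}
Let $\delta=\delta_1+\dots+\delta_e$ and $\mathcal M=\binom{l+e+\delta}{\delta}$.
There is an absolute constant $C$ with the following property.
If $k$ is a number field, or a finite field with more than $\mathcal M^C$ elements, then a regular point can be computed deterministically in $(\mathcal ML)^{O(1)}$ bit operations.
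Over a number field, its coordinates are integers with $O(\log(\mathcal ML))$ bits.
\end{theorem}

\begin{proof}
\emph{Step 1: a function to minimize.}
We use $\chi_w$ for $w=y_j$ and the system $E$, and for $w=y_j-y_j'$ and the doubled system $(E(a,y),E(a,y'))$.
These polynomials are monic in $T$, of degree less than $K:=\rho^2+1$.
Put
\[
\mathcal N(a,\eta):=\prod_w\chi_w(a,\eta^K,\eta)\,\chi_w(a,\eta^K,\eta^{-1}),\qquad\ord(a_0):=\ord_\eta\mathcal N(a_0,\eta).
\]
Each of the two substitutions sends the monomials $\eps^iT^j$ with $0\le j<K$ to distinct powers of $\eta$.
So $\ord(a_0)$ is finite for every $a_0$.
The trailing coefficient of $\mathcal N$ in $\eta$ is the product of the trailing and leading coefficients in $T$ of all the $\psi_w$.
By the Appendix, there is an explicit $N=\mathcal M^{O(1)}$ that bounds both $\deg_a\mathcal N$ and the absolute values of the exponents of $\eta$.
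Also, $\ord(a_0)$ is computable in polynomial time.

Suppose that $a_0$ minimizes $\ord$ on $\bar k^l$. We show that $a_0$ is regular.
The leading and trailing coefficients of the $\psi_w$ do not vanish at $a_0$.
So the degrees are preserved, and all nonzero roots of the $\psi_w$ are units of $\mathcal O$.
Extend the $\eps$-adic valuation to the algebraic closure of $\Omega(\eps)$.
The roots of $\psi_w$ are the residues of those values of $w$, at solutions of the deformed system, that have nonnegative valuation.
Hence the difference of two roots of $\psi_{y_j}$ is a root of $\psi_{y_j-y_j'}$.
If it is nonzero, it is a unit, so distinct roots remain distinct under $\varphi$.

\emph{Step 2: recognizing a minimum over a finite field.}
Let $A\subseteq\mathbb A^l$ be an affine subspace through $a_0$, with coordinates $t_1,t_2,\ldots$ centered at $a_0$.
We show how to decide whether $a_0$ minimizes $\ord$ on $A(\bar k)$.
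Since $A$ is irreducible, it is enough to do this for each factor of $\mathcal N$.

Write the restriction of a factor to $A$ as $\eta^iQ$, where $Q\in k[\eta,t_1,t_2,\ldots]$ is not divisible by $\eta$.
The order of this factor is minimal at $a_0$ if and only if $Q(0)\ne0$.
No component of $V(Q)$ lies in $\{\eta=0\}$, so this means that $0$ is outside the closure of $\{Q=0,\ \eta\ne0\}$.
The latter set is the projection of the solutions with $\eta\ne0$ of
\[
E_i(a,y)=\eta^Ky_i^{\delta_i}\ \ (1\le i\le e),\qquad w=\eta\ \text{ (respectively, }\eta w=1),\qquad a\in A.
\]
For $w=y_j-y_j'$, the first $e$ equations are repeated for $y'$.

Apply Proposition~\ref{prop:closure}, giving weight $K$ to all variables other than $\eta$.
Then $\Sigma=O(K\delta)$.
A monomial of weight at most $3\Sigma+1$ has degree $O(K\delta)$ in $\eta$, and degree $O(\delta)$ in the other variables, of which there are at most $l+2e$.
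By \eqref{eq:binom} and $\rho\le\mathcal M$, the test takes $\mathcal M^{O(1)}$ field operations.

\emph{Step 3: descent.}
Fix $N+1$ distinct scalars and start with $a_0=0$.
Suppose that $a_0$ does not minimize $\ord$ on $A$, where initially $A=\mathbb A^l$.
The minimum on $A$ is attained everywhere outside a hypersurface of degree at most $N$.

If $\dim A\ge2$, take $N+1$ hyperplanes of $A$ from a pencil through $a_0$.
One of them is not contained in that hypersurface.
So Step~2 finds a hyperplane on which $a_0$ is not a minimum, and we replace $A$ by it.
When $A$ is a line, we evaluate $\ord$ at $N+1$ of its points and find one better than $a_0$.
We then restart from this point with $A=\mathbb A^l$.
After at most $2N$ improvements we reach a global minimum.
If $p>N$, all subspaces and points can be taken over $\mathbb F_p$.

\emph{Step 4: number fields.}
Multiplying all $E_i$ by one integer only rescales $\eps$, so we may assume that their coefficients lie in $\mathbb Z[\omega]$.
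Then $\mathcal N$ is defined over $\mathbb Z[\omega]$, and with the $\delta_i$ fixed its construction commutes with reduction modulo a maximal ideal.
Fix a nonzero scalar coefficient of the trailing coefficient of $\mathcal N$.
By the Appendix, its norm has at most $h$ bits, for an explicit $h=(\mathcal ML)^{O(1)}$.

For each of the first $h+1$ primes $p>N$, choose a maximal ideal of $\mathbb Z[\omega]$ over $p$.
Run Step~3 over its residue field, and lift the resulting point of $\mathbb F_p^l$ to $\{0,\ldots,p-1\}^l$.
At least one of these primes does not divide the norm.
For that prime, the trailing coefficient of $\mathcal N$ is nonzero at the lifted point.
So a lifted point with the least value of $\ord$ is a global minimum.
\end{proof}

\section{Bound for the running time}\label{sec:time}

\begin{theorem}\label{thm:time}
Let $M=\binom{n+md}{n}$.
Let $k$ be a number field, or a finite field with more than $M^{C'}$ elements, where $C'$ is a suitable absolute constant.
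Algorithm~\ref{alg:main} lists every prime component of $I$ of codimension $c\le m$ exactly once, with $\deg g_P\le c(d-1)$.
It is deterministic.
It takes $(ML)^{O(1)}$ bit operations over a number field, and $(MLp)^{O(1)}$ bit operations in characteristic $p$.

If $g_c$ is the sum of the $g_P$ over the components of codimension $c$, then $(f_1,\ldots,f_c):g_c$ is the intersection of these components.
\end{theorem}

\begin{proof}
We first go through the steps of Algorithm~\ref{alg:components}.
In every call to $\regular$ we have $l+e=O(n)$ and $\delta=O(cd)$, so $\mathcal M=M^{O(1)}$ by~\eqref{eq:binom}.

\emph{Step~\ref{st:coord}.}
By Lemma~\ref{lem:hankel} and Proposition~\ref{prop:count}, the new coordinates are good.

\emph{Step~\ref{st:fiber}.}
Consider $f(0,y)=0$ as a system without parameters.
For every linear form $w$, we can compute $\psi_w\in k[T]$.
It is nonzero, has degree at most $\rho\le(d+1)^c$, and vanishes at $w(z)$ for every isolated solution $z$.

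Suppose that we have at most $\rho$ candidates for $(z_1,\ldots,z_{j-1})$.
Append to each of them all roots of $\psi_{y_j}$.
Choose $w=\sum_{i\le j}\theta^{i-1}y_i$ separating the resulting tuples; at most $c\rho^4$ values of $\theta$ fail.
Keep the tuples with $\psi_w(w)=0$, so that at most $\rho$ remain.
Their coordinates are roots of the $\psi_{y_i}$, and their residue fields are generated by roots of $\psi_w$.
Hence the bit sizes do not accumulate as $j$ grows.
When $j=c$, we select the solutions of the system and apply Lemma~\ref{lem:isolated}.

\emph{Expansion of the branches.}
The remaining steps need $\xi_z(\tau v)$ to polynomial precision, for a given $v\in k^r$.
For the system of Step~\ref{st:coord}, put
\[
\Psi(\tau,T):=\psi_{y_j}(B_0,b_0+\tau v,T).
\]
Since $\Psi(0,T)\ne0$, this is the trailing coefficient in $\eps$ of the restriction of $\chi_{y_j}$ to the line, so we can compute it.
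The point $\xi_z(\tau v)$ is an isolated solution of $f(\tau v,y)=0$, because $V(f)$ coincides with $Z$ near $(0,z)$.
By Lemma~\ref{lem:limit}, its $j$-th coordinate $\xi$ is a root of $\Psi$.

By regularity, setting $\tau=0$ preserves the degree of $\Psi$ and the number of its distinct roots.
So $\xi$ is the only root that specializes to $z_j$.
It is separable over $k(\tau)$, since it lies in $k(z)((\tau))$.
Hence it is a simple root of the squarefree part $\tilde\Psi$ of $\Psi$, and $z_j$ is a simple root of $\tilde\Psi(0,T)$.
Newton iteration now gives $\xi$ in time polynomial in the precision and the size of the data.
The multiplicity of the component plays no role, even if it is divisible by $p$.

The series $(\tau v,\xi_z(\tau v))$ is constant if $v=0$. Otherwise it is a smooth branch of an irreducible curve $\Gamma\subseteq Z$ of degree at most $D$.
By B\'ezout's inequality, $h\in R_{\le cd}$ vanishes on it as soon as it vanishes to order $cdD+1$.
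So the spaces $W_z$ are found by linear algebra.

\emph{Step~\ref{st:loop}.}
Let $P_z$ be the prime component through $(0,z)$.
Always $W_z\supseteq(P_z)_{\le cd}$.
Suppose that a basis element $h$ of $W_z$ is not in $P_z$.
Let $X$ be the union of the components of $Z$ on which $h$ does not vanish identically.

The isolated solutions of $f(v,y)=0$, $y_{c+1}h(v,y)=1$ give distinct points of $X\cap\pi^{-1}(v)$ at which $h\ne0$.
For generic $v$ there are $\deg X$ of them, and no fiber of $X$ has more than $\deg X$ points.
By Proposition~\ref{prop:count}, for the computed $v$ the polynomial $h$ has no zero on $X\cap\pi^{-1}(v)$.
If $v=0$, this says that $h(0,z)\ne0$.
Otherwise the curve $\Gamma\subseteq X$ is finite over the line through $0$ and $v$, so it meets $\pi^{-1}(v)$.
In both cases $h(\tau v,\xi_z(\tau v))\ne0$, and the step restarts.

Each restart decreases $\sum_z\dim W_z\le DM$.
So the step ends after at most $DM$ restarts, with $W_z=(P_z)_{\le cd}$ for all $z$.
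Over a number field, suppose that the coordinates of the vectors in $\mathcal V$ have at most $\lambda$ bits.
A basis of $W_z$ computed from $\mathcal V$ has size $(ML\lambda)^{O(1)}$, so the coordinates of the next vector have $O(\log(ML\lambda))$ bits by Theorem~\ref{thm:regular}.
Thus $\lambda=O(\log(ML))$ throughout.

\emph{Step~\ref{st:out}.}
By Theorem~\ref{thm:saturation}, applied to $(f_1,\ldots,f_c)$, we have $W_z=W_{z'}$ if and only if $P_z=P_{z'}$.
So the groups correspond to the prime components $P$ of codimension $c$, and their sizes are the degrees.

Write $\Delta=\sum_\alpha\Delta_\alpha(u,y)\,y'^\alpha$.
Then $g_P=\sum_\alpha\Delta_\alpha\Tr_{V(P)}(y^\alpha)$.
Each trace is a polynomial of degree at most $\sigma$.
To find its value at $v$, we sum the series $\xi_z(\tau v)^\alpha$ over the group, truncate after $\tau^\sigma$, and set $\tau=1$.
We interpolate the traces from the $\binom{r+\sigma}{r}\le M$ points $(\theta_{i_1},\ldots,\theta_{i_r})$ with $i_1+\dots+i_r\le\sigma$, where $\theta_0,\ldots,\theta_\sigma$ are distinct scalars.
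By Proposition~\ref{prop:colon}, $P=(f_1,\ldots,f_c):g_P$.

\emph{Algorithm~\ref{alg:main}.}
We may assume that the $F_i$ are linearly independent, so that $s\le M$.
Membership in a computed prime is the linear system (ii) of Proposition~\ref{prop:colon}.
By Lemma~\ref{lem:admissible}, each round tries at most $sd^{c-1}$ values of $\theta$, and the output is correct.
Over a number field these values are small integers, so the size of $f_c$ does not depend on the sizes of the earlier outputs.
The last claim follows from Proposition~\ref{prop:colon}, because \eqref{eq:g} is additive in $X$.
\end{proof}

\begin{remark}\label{rem:fields}
If a finite field $k$ is too small, we replace it by a large enough extension whose degree is a prime greater than $d^m$ and bounded by $M^{O(1)}$.
Such an extension can be constructed within the same time bound \citep{Sh90}.
A prime component of codimension at most $m$ has at most $d^m$ geometric components, so it stays prime.
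The coefficients of the output then lie in the extension.

The factor $p$ in the running time comes only from factoring polynomials and from constructing this extension.
The absolutely irreducible component through $(0,z)$ is defined over $k(z)$, so it is among the components found by running the algorithm over $k(z)$.
\end{remark}

\section*{Appendix}

We record the facts about $\chi_w$ used in Sections~\ref{sec:parameters} and~\ref{sec:time}.
The notation is that of Definition~\ref{def:regular} and Theorem~\ref{thm:regular}.

For a graded order on the monomials in $y$, the polynomials $y_i^{\delta_i}-\eps^{-1}E_i$ are monic, with pairwise coprime leading monomials.
So the $\rho$ monomials $y^\alpha$ with $\alpha_i<\delta_i$ form a basis of the quotient.
This remains true after specializing $a$ or reducing the coefficients.
These monomials have degree less than $\delta$, so $\rho\le\mathcal M$.

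The rewriting rule $y_i^{\delta_i}\mapsto\eps^{-1}E_i$ lowers the degree in $y$.
Hence the normal form of a monomial of degree at most $\delta$ has degree at most $\delta$ in $\eps^{-1}$ and at most $\delta^2$ in $a$.
These normal forms give the matrix of multiplication by a linear form $w$, so
\[
\deg_{\eps^{-1}}\chi_w\le\rho\delta,\qquad\deg_a\chi_w\le\rho\delta^2.
\]

Over a number field, fix a complex embedding and let $\|\cdot\|$ be the sum of the absolute values of the coefficients.
Put $\Lambda=\max(1,\|E_1\|,\ldots,\|E_e\|)$.
The normal forms have norm at most $\Lambda^\delta$, so
\[
\|\chi_w\|\le\rho!\,\bigl(1+\|w\|\Lambda^\delta\bigr)^\rho.
\]
The same bounds hold for the doubled system, with $\rho^2$ and $2\delta$ in place of $\rho$ and $\delta$.
Multiplying over the $4e$ factors of $\mathcal N$, and over all embeddings, gives the numbers $N$ and $h$ in the proof of Theorem~\ref{thm:regular}.

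The algorithms compute $\chi_w$ only after restricting $a$ to a point or a line.
We then tabulate the normal forms of the at most $\mathcal M$ monomials of degree at most $\delta$, in order of increasing degree.
It remains to take one determinant of size $\rho$ whose entries are polynomials in at most three variables.
The cost is polynomial in $\mathcal M$ and the bit size of the data.

\end{document}
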